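\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{hypothesis}{Hypothesis}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}

\title{Hardness of approximating the Fr\'echet distance\\ within any constant factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The article studies how well the Fr\'echet distance between polygonal curves, closed or open, can be approximated in almost linear time.
It is proved for every $C\ge1$ that an algorithm which approximates the distance between curves with $n$ vertices within the factor $C$ in $O(n^{1+\gamma})$ time, $\gamma=10^{-9}C^{-5}$, gives an exponential gain over exhaustive search for satisfiability of all Boolean circuits of sublinear depth.
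This holds already for curves on a line and for simple polygons in the plane, whereas the earlier lower bounds for such curves stop at the factor $3$.
\end{abstract}

\section{Introduction}
The Fr\'echet metric takes into account the order in which curves are traversed and is a standard tool for comparing contours and trajectories.
Alt and Godau \cite{AG} compare the distance between open curves with a threshold in quadratic time, and Schlesinger, Vodolazskiy and Yakovenko \cite{SVY} reach the same bound for closed curves.
Exact algorithms have since gained only logarithmic factors \cite{CH}.
This is explained by a conditional lower bound of Bringmann \cite{Bri}, which Buchin, Ophelders and Speckmann \cite{BOS} extended to all approximation factors below $3$.
Larger factors allow much faster algorithms for open curves with $n$ vertices.
A constant factor was first reached in strongly subquadratic time in \cite{CHZ}, and any factor above $3$ can be reached in about $n^{5/3}$ time \cite{HO}.
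Recently Huang, Wang and Zhang \cite{HWZ} obtained $O(n^{1+\eps})$ time for every $\eps>0$, with a constant factor that grows roughly doubly exponentially in $1/\eps$.
These results leave open whether some fixed factor can be reached in $n^{1+o(1)}$ time.

This paper gives a conditional negative answer: the factor of an $O(n^{1+\eps})$-time algorithm has to grow at least as $\eps^{-1/5}$.
We do not assume the Strong Exponential Time Hypothesis, a refutation of which was announced in October 2026 (see \cite{HWZ,SH}).
We use a much weaker assumption on circuits of sublinear depth, which goes back to \cite{AHVW}.
Section \ref{Def} states the problem and the assumption.
Section \ref{Strings} replaces curves with weighted strings and ends by comparing our reduction with the known ones.
Sections \ref{Formal} and \ref{Constr} construct the strings, and Section \ref{Result} contains the theorem.

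\section{Problem definition}\label{Def}
\begin{definition}
A polygonal curve with vertices $x_0,\dots,x_n\in\mathbb R^k$ is the map $X:[0,n]\to\mathbb R^k$ that is linear between consecutive integers and satisfies $X(i)=x_i$.
It is closed if $x_n=x_0$, and then it is extended periodically.
\end{definition}
\begin{definition}
A traversal of $X$ is a function $X\circ p$, where $p$ is a continuous non-decreasing map of $[0,1]$ onto $[0,n]$.
For a cyclic traversal of a closed curve, $p$ maps $[0,1]$ onto any interval of length $n$.
\end{definition}
\begin{definition}
The Fr\'echet distance $\delta(X,Y)$ is the infimum of $\max_\tau\|\varphi_X(\tau)-\varphi_Y(\tau)\|$ over traversals $\varphi_X$ of $X$ and $\varphi_Y$ of $Y$.
The distance $\delta_c(X,Y)$ between closed curves is the same infimum over cyclic traversals.
The discrete distance $\delta_d(X,Y)$ is defined like $\delta(X,Y)$ for traversals that jump from each vertex to the next one.
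\end{definition}
An algorithm approximates a distance within the factor $C$ if, with probability at least $2/3$, its output lies between the distance and $C$ times the distance.

All circuits below consist of Boolean gates with at most two inputs.
Circuits with $N$ inputs and depth $o(N)$ have size $2^{o(N)}$. They express all formulas of size $2^{o(N)}$, in particular conjunctive normal forms with subexponentially many clauses of any width.
\begin{hypothesis}
There is a function $s(N)=o(N)$ such that satisfiability of circuits with $N$ inputs and depth $s(N)$ cannot be decided by a bounded-error randomized algorithm in $O(2^{(1-\gamma)N})$ time for any $\gamma>0$.
\end{hypothesis}
Assumptions of this kind were introduced in \cite{AHVW} and applied to the exact Fr\'echet distance in \cite{AB}.
To our knowledge, the recently announced satisfiability algorithms do not contradict the Hypothesis.
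The problem is to derive from it a polynomially superlinear lower bound for every constant factor $C$.

From now on $C\ge1$ is fixed and
\[
H=\lfloor 10C\rfloor+1,\qquad K=2H .
\]
Constants in $O(\cdot)$ may depend on $C$, the number $N$ is sufficiently large, and $\tO(x)$ means $x\cdot2^{o(N)}$.
All terms $o(1)$ tend to zero uniformly as $N\to\infty$.

\section{Weighted strings and alignments}\label{Strings}
\begin{definition}
A letter consists of a name and a height from $\{1,\dots,H\}$. A letter of height $H$ is a top letter.
An alignment of two strings of letters is an order-preserving one-to-one pairing of some letters of the first string with letters of the second string that have the same names.
\end{definition}
\begin{definition}
An alignment is tight if the heights in every pair differ by at most $1$ and all unpaired letters have height $1$.
It is covering if all top letters of both strings are paired.
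\end{definition}
Let the names be bit strings of a common length $q$.
Represent a letter with the name $b_1\dots b_q$ and the height $h$ by the path on the real line through the points
\[
0,\ 4h,\ (1+b_1)h,\ 4h,\ \dots,\ 4h,\ (1+b_q)h,\ 4h,\ 0 .
\]
Represent a string by the closed curve that goes from $-H$ to $0$, passes the paths of all its letters, and returns to $-H$.

\begin{lemma}\label{Curves}
Let curves $X$ and $Y$ represent two strings.
If the strings have a tight alignment, then $\delta_c(X,Y)\le\delta(X,Y)\le4$.
If they have no covering alignment, then $\delta(X,Y)\ge\delta_c(X,Y)\ge H/2$.
\end{lemma}
\begin{proof}
Given a tight alignment, pass paired letters simultaneously, vertex by vertex, and pass an unpaired letter while the other curve waits at $0$.
The distance never exceeds $4$.

Now let two cyclic traversals stay at a distance less than $H/2$.
When $X$ is at $-H$, the curve $Y$ is negative. Counting time from this moment, both curves pass their letters in order.
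For a letter of height greater than $H/2$, call its body the time interval during which the curve is in this letter and is at least $H/2$.
During a body the other curve is positive and cannot change its letter.
Hence pairing the letters whose bodies intersect is one-to-one and preserves order.

Consider a top letter, say of $X$, with a name $b$. Let $\tau_0<\dots<\tau_q$ be moments at which $X$ is at its $q+1$ peaks.
At these moments $Y>7H/2$. Thus $Y$ is in a letter of some height $h>7H/8$ with some name $b'$, and the two letters are paired.
The letter of $Y$ exceeds $3H$ on exactly $q+1$ separate arcs, and $Y$ drops below $5H/2$ between $\tau_{i-1}$ and $\tau_i$.
So the moments $\tau_i$ fall on consecutive arcs.
The minima of the curves on $[\tau_{i-1},\tau_i]$ are therefore $(1+b_i)H$ and $(1+b_i')h$.
They differ by less than $H/2$, which forces $b_i=b'_i$.
The pairs that contain a top letter form a covering alignment.
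\end{proof}

The known reductions \cite{Bri,BOS,AB} give one half of the variables to each curve and compare gadgets for all pairs of half-assignments.
If three of the four pairs formed by two gadgets of each curve are close, then the fourth pair is at most three times as far. This limits the gap to $3$.

In our reduction an assignment is described by an edge of a bipartite graph without short cycles, together with variables shared by both curves.
Letters are placed on two lines, where each vertex of the graph owns an interval called its chamber.
Each edge label defines an increasing map from one line to the other, that is, a track in the free space diagram.
An alignment may run at a small offset from a track, and we use this offset as memory.
In every chamber it executes a program that evaluates the circuit and adds the result to the lowest digit of the offset.
An alignment has to start with the offset $0$ and finish with the offset $1$.
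The strings are much shorter than $2^N$ because one chamber serves all edges at its vertex, and each instruction needs only a small quotient of the graph.
A covering alignment may also follow a composition of several tracks. The main work is to show that its offset then behaves as a signed sum of correct computations.

The absence of short cycles was used to obtain large gaps for graph problems by Abboud, Bringmann, Khoury and Zamir \cite{ABKZ}.
We also borrow three classical devices: graphs of large girth from free groups of matrices \cite{Mar}, restriction of polynomials to curves through given points \cite{ALMSS}, and register programs that erase their intermediate results \cite{Ben,BC}.

\section{Formal properties of programs, graphs and tracks}\label{Formal}
Let $c$ be the number of sets $I\subset\{1,\dots,2K\}$ with $|I|\le K$.
A tuple in $\{0,1\}^c$ is \emph{legal} if it has the form $\big(\prod_{i\in I}y_i\big)_{|I|\le K}$ for some $y\in\{0,1\}^{2K}$. The tuple determines $y$.

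\begin{lemma}\label{Indep}
If a signed sum of at most $K$ legal tuples is zero, then the same signed sum of the values of any function on these tuples is zero.
\end{lemma}
\begin{proof}
Let $y$ be one of the points that define the tuples. For each of the other points choose a coordinate in which it differs from $y$.
A product of literals in these coordinates equals $1$ at $y$ and $0$ at the other points.
Its degree is less than $K$, so it is a linear function of the tuple.
Therefore the signs of the occurrences of $y$ add up to zero.
\end{proof}

\begin{definition}
A program with integer registers $\rho=(\rho_0,\dots,\rho_{R-1})$ is a sequence of instructions. Each of them adds a bit to a target register $\rho_j$ or subtracts a bit from it.
In an input instruction this bit is a product of at most $K$ input bits.
In a control instruction it is a function of $c$ registers with indices greater than $j$, whose contents must form a legal tuple.
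\end{definition}

\begin{lemma}\label{Program}
For a circuit of depth $s\ge1$ one can construct in $2^{O(s)}$ time a program with $R=O(s)$ registers and the following property.
If $\rho_1,\dots,\rho_{R-1}$ are initially zero, then on every input they stay in $\{0,1\}$ and finish at zero.
Exactly one instruction has the target $\rho_0$, and it adds the output of the circuit.
\end{lemma}
\begin{proof}
Place groups $\Gamma_{s-1},\dots,\Gamma_0$ of $c$ registers after $\rho_0$ in this order.
Regard the inputs as gates of depth $0$.
By induction on $i$ we add or subtract a product of at most $K$ gates of depth at most $i$. The groups $\Gamma_{i-1},\dots,\Gamma_0$ are zero before and after this operation, and the target precedes them.

For $i=0$ one input instruction suffices.
For $i>0$ the product is a function of $2K$ gates $y_1,\dots,y_{2K}$ of depth less than $i$, possibly with repetitions.
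Add the $c$ products of at most $K$ of these gates to the registers of $\Gamma_{i-1}$, execute one control instruction, and subtract the same $c$ products.
For $i=s$ this takes at most $(2c+1)^s$ instructions.
\end{proof}

Let us define the graph. Let $\mathcal A$ be an integral domain of characteristic $0$ and let $\xi,\eps$ be indeterminates. For $t\in\mathcal A$ put
\[
E^+(t)=\begin{pmatrix}1&\eps t\\0&1\end{pmatrix},\qquad
E^-(t)=\begin{pmatrix}1&0\\\eps t&1\end{pmatrix},\qquad
g_t=E^+(t)E^-(t).
\]
A matrix $(m_{ij})$ congruent to the identity modulo $\eps$ acts by $x\mapsto(m_{11}x+m_{12})/(m_{21}x+m_{22})$ on the series
\begin{equation}\label{Series}
x=\xi+x_1\eps+\dots+x_K\eps^K\pmod{\eps^{K+1}},\qquad x_j\in\mathcal A[\xi].
\end{equation}
The bipartite graph $G(\mathcal A)$ has a left and a right copy of the series (\ref{Series}) as its vertices.
An edge with the label $t$ joins a left vertex $x$ to the right vertex $g_t(x)$.
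The ends of an edge determine its label, because $g_t$ increases $x_1$ by $t(1-\xi^2)$.

\begin{definition}
A word $w$ is a sequence of labels $t_1,\dots,t_k$ without equal neighbours, together with a starting side.
The map $g_w$ applies $g_{t_1},g_{t_2}^{-1},g_{t_3},\dots$ in turn if $w$ starts on the left, and $g_{t_1}^{-1},g_{t_2},\dots$ if it starts on the right.
\end{definition}
The same notation is used for other families of bijections indexed by labels.
Cancelling equal neighbours turns any sequence of labels into a word without changing its map or the parity of its length.

\begin{lemma}\label{Girth}
Let $w$ be a non-empty word of even length $k\le K$ and let $g_w=(m_{ij})$.
Then $m_{12}+(m_{11}-m_{22})\xi-m_{21}\xi^2$ is not divisible by $\eps^{K+1}$.
In particular, $G(\mathcal A)$ has no cycles of length at most $K$.
\end{lemma}
\begin{proof}
If $w$ starts on the left, then
\[
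g_w=E^-(-t_k)\,E^+(t_{k-1}-t_k)\cdots E^-(t_3-t_2)\,E^+(t_1-t_2)\,E^-(t_1).
\]
A conjugation merges the two extreme factors.
So $g_w$ is conjugate to a product of $k-1$ or $k$ alternating factors $E^+,E^-$ with non-zero arguments. The same holds for a word that starts on the right.
The leading coefficient in $\eps$ of such a product is a non-zero multiple of a matrix unit.
Hence $g_w=I+\eps^jJ+\cdots$ with $1\le j\le K$ and $J\ne0$.
The trace of $J$ is zero because $\det g_w=1$. Therefore $J_{12}+(J_{11}-J_{22})\xi-J_{21}\xi^2\ne0$.
This polynomial is also the coefficient of $\eps^j$ in $g_w(x)-x$ for every series (\ref{Series}), so $g_w$ fixes no vertex.
\end{proof}

Now let $\Psi$ be a circuit with $N$ inputs and depth $o(N)$.
Put $d=6K^5$ and let $M$ be a power of two. For $1\le j\le K$ let $\mathcal P_j\subset\mathbb Z[\alpha,\beta]$ consist of the polynomials
\[
\sum_{p,q=0}^{jd}a_{pq}\prod_{p'\ne p}(\alpha-p')\prod_{q'\ne q}(\beta-q'),\qquad a_{pq}\in\{0,\dots,M^j-1\},
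\]
where $p'$ and $q'$ range over $\{0,\dots,jd\}$.
The value of this polynomial at a point $(p,q)$ of the grid $\{0,\dots,jd\}^2$ is $a_{pq}$ times a fixed non-zero integer.

Let $G$ be the subgraph of $G(\mathbb Z[\alpha,\beta])$ formed by the edges with labels in $\mathcal P_1$. From now on labels are taken from $\mathcal P_1$.
Write $x_j=\sum_ix_{ji}\xi^i$. The \emph{core} $V_0$ consists of the left vertices such that $x_{ji}\in\mathcal P_j$ for $i\le j+1$ and $x_{ji}=0$ for $i>j+1$.
The \emph{level} $\lambda(v)$ of a vertex is its distance from the core in $G$.
Put
\[
\Delta=|\mathcal P_1|=M^{(d+1)^2},\qquad \Theta=\Delta^{21K^5}.
\]
Since $\log_M|V_0|=\sum_jj(j+2)(jd+1)^2$, we have $\Delta\le|V_0|\le\Delta^{2K^5}$.
We assume that $N$ is a multiple of the constant $\log_M(\Theta|V_0|\Delta)$ and choose $M$ so that
\begin{equation}\label{Count}
2^N=\Theta\,|V_0|\,\Delta\le\Delta^{24K^5}.
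\end{equation}

The \emph{blocks} of an edge $(x,g_t(x))$ are the grid values of $t$ and of all $x_{ji}$ with $i\le j+1$. Their number is constant.
A block is valid if it corresponds to a number $a_{pq}$ in the permitted range.
The bits of a valid block are the binary digits of $a_{pq}$, and the bits of an invalid block are zero.
By (\ref{Count}) we can identify the inputs of $\Psi$ with the bits of all blocks and of an additional number $z\in\{0,\dots,\Theta-1\}$.

Introduce one more input for every block, which tells whether the block is valid.
Apply Lemma \ref{Program} to the conjunction of $\Psi$ and these inputs.
Concatenate $\Theta$ copies of the resulting program, one for every value of $z$, and call the result the \emph{long program}.
Its input is an edge. It has $R=o(N)$ registers and $m=\tO(\Theta)$ instructions. Put
\[
B=2K+1,\qquad U=B^R,\qquad L=NU^2,\qquad W=3Lm/2 .
\]
Note that $U,L=\tO(1)$ and $W=\tO(\Theta)$.

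Only a finite part of $G$ can be used, so the computation has to fade out away from the core.
We assign register \emph{weights} $\omega(\lambda)=(\omega_0,\dots,\omega_{R-1})$ and a \emph{half-length} $\ell(\lambda)$ to every level.
\begin{itemize}
\item For $\lambda\le H$ let $\omega_j=B^j$. At each further level decrease by $1/N$ the first positive weight among $\omega_1,\dots,\omega_{R-1}$, if there is one. Thus $\omega_0=1$ always, and the other weights vanish at all levels from $D_0=H+NU$ on.
\item For $\lambda\le D_0+2H$ let $\ell(\lambda)=W$. After that let $\ell(\lambda+1)=\max\{1,\ell(\lambda)/(1+1/L)\}$.
\end{itemize}
Let $D=\tO(1)$ be the first level with $\ell(D)=1$. Let $V$ be the set of vertices of level at most $D$, and write $\ell_v=\ell(\lambda(v))$.
If $\ell_v>1$, then all neighbours of $v$ belong to $V$.

\begin{lemma}\label{Views}
The following statements hold.
\begin{itemize}
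\item[(a)] $|V|=\tO(|V_0|)$. For a vertex in $V$ the polynomial $x_j$ has degree at most $jd$ in each of $\alpha,\beta$, degree at most $j+1$ in $\xi$, and coefficients of size $\tO(M^j)$.
\item[(b)] An edge with its left end in $V$ has only valid blocks if and only if this end is in the core.
\item[(c)] For the $i$-th instruction of the long program there is a homomorphism $\psi_i:\mathbb Z[\alpha,\beta]\to\mathbb Q[\tau]$, from a family of constant size, such that $|\psi_i(V)|=\tO(\Delta^{1/2})$. For an input instruction, the added or subtracted bit depends only on the image of the edge in $G(\mathbb Q[\tau])$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The vertex is $g_w(x)$ with $x\in V_0$ and $w$ of length at most $D$.
The coefficient of $\eps^j$ in an entry of $g_w=(m_{ij})$ is a signed sum of at most $(2D)^j$ products of $j$ labels.
So $m_{11}x+m_{12}$ satisfies the stated bounds.
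Since $m_{21}$ is divisible by $\eps$, the series $m_{21}x+m_{22}=1+\cdots$ satisfies them with $j$ in place of $j+1$, and so does its inverse modulo $\eps^{K+1}$.
Multiplication gives the bounds for $g_w(x)$.
Each of the $(j+2)(jd+1)^2$ coefficients of $x_j$ takes $\tO(M^j)$ values, whence $|V|=\tO(|V_0|)$.

(b) A polynomial of degree at most $jd$ in each variable is determined by its grid values.

(c) An input instruction depends on at most $K$ blocks. For a control instruction take any one block.
Choose $\alpha(\tau),\beta(\tau)\in\mathbb Q[\tau]$ of degree less than $K$ such that the curve $(\alpha(\tau),\beta(\tau))$ passes through the grid points of these blocks at $\tau=1,2,\dots$
Let $\psi_i$ be the substitution of these polynomials. It maps edges to edges, and the image of an edge determines the chosen blocks.
The polynomial $\psi_i(x_j)$ has at most $2jdK(j+2)$ coefficients. They have size $\tO(M^j)$ and a constant common denominator.
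Since $\sum_j2j^2(j+2)dK\le3K^5d=d^2/2$, the number of images is $\tO(\Delta^{1/2})$.
\end{proof}

The next lemma draws the graph on two real lines, the left one and the right one, so that tracks of different short words stay far apart.

\begin{lemma}\label{Tracks}
In $\tO(\Theta)$ time one can construct an interval on each line, with the union $\Omega$, disjoint chambers $I_v\subset\Omega$ of length $2\ell_v$ on the side of $v$ for all $v\in V$, left points $a_0<a_1$, and increasing piecewise linear bijections $f_t$, $t\in\mathcal P_1$, of the left line onto the right line with the following properties.
\begin{itemize}
\item[(a)] All slopes of $f_t$ lie between $(1+1/L)^{-1}$ and $1+1/L$.
\item[(b)] If a left vertex $v$ and $g_t(v)$ belong to $V$, then $f_t$ maps $I_v$ affinely onto $I_{g_t(v)}$.
\item[(c)] If $u\in\Omega$ and $w\ne w'$ are words of odd length at most $H$ that start on the side of $u$, then $|f_w(u)-f_{w'}(u)|\ge4HU$.
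\item[(d)] For every word $w$ of length at most $H$ that starts on the left, the $4HU$-neighbourhoods of $f_w(a_0)$ and $f_w(a_1)$ lie in $\Omega$. The first precedes all chambers of its line and the second follows them.
\item[(e)] Both $|V|$ and the length of $\Omega$ outside the chambers are $O(\Delta^{20K^5})$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $\bar K=K+2$, $Z=M^{\bar K}$ and $T=Z^{\bar K^3d^2}$. Then $T=2^{\Omega(N)}$, and $T\le\Delta^{2K^4}$ because $K\ge22$.
Call an integer polynomial small if its degrees in $\alpha$ and $\beta$ are less than $\bar Kd$, its degree in $\xi$ is less than $\bar K$, and its coefficients are less than $Z/4$ in absolute value.
The substitution
\[
\alpha=Z,\qquad\beta=Z^{\bar Kd},\qquad\xi=Z^{(\bar Kd)^2}
\]
maps different small polynomials to different integers of absolute value less than $T$.
The polynomials $x_j$ of all vertices in $V$ are small by Lemma \ref{Views}.
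For a word of length at most $K$, the matrix $g_w$ is a product of at most $K+1$ factors $E^\pm$.
So the coefficients of the powers of $\eps$ in its entries, and in the expression of Lemma \ref{Girth}, are small too.

Substitute also $\eps=T^{-10}$. A vertex $v\in V$ becomes a number $\nu(v)=\xi+O(\eps T)$, and different vertices of one side are at least $\eps^K/2$ apart.
A word of length at most $K$ becomes a real fractional linear map with
\[
g_w(x)-x=\frac{m_{12}+(m_{11}-m_{22})x-m_{21}x^2}{m_{21}x+m_{22}},\qquad g_w'(x)=(m_{21}x+m_{22})^{-2}.
\]
Let $|x-\xi|\le\eps T^4$. The denominator is $1+O(\eps T^2)$.
The numerator is $\sum_{i\ge1}\eps^iq_i(x)$ with quadratic polynomials $q_i$ such that $q_i(x)=O(T^3)$ and $q_i(x)-q_i(\xi)=O(\eps T^6)$.
Thus $g_w(x)-x=O(\eps T^3)$.
If $w$ is non-empty and has even length, then by Lemma \ref{Girth} the first non-zero $q_j$ has $j\le K$, and $q_j(\xi)$ is a non-zero integer.
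In this case $|g_w(x)-x|\ge\eps^K/2$.

For an edge $(v,v')$ with both ends in $V$ and the matrix $g_t=(m_{ij})$, the expression $(m_{21}v+m_{22})v'-(m_{11}v+m_{12})$ is a polynomial in $\eps$ divisible by $\eps^{K+1}$.
After the substitution its coefficients are $O(T^3)$. Hence $g_t(\nu(v))-\nu(v')=O(\eps^{K+1}T^3)$.

Move the origin to $\xi$ and take $\eps^K/T$ as the unit of length.
The range of $x$ becomes $[-P,P]$ with $P=T^{10K-5}\le\Delta^{20K^5}$, and the estimates read as follows.
\begin{itemize}
\item The points $\nu(v)$ of one side are $O(P/T)$ in absolute value and at least $T/2$ apart.
\item Words of length at most $K$ have derivative $1+O(1/T)$ and move points by $O(P/T)$. Non-empty words of even length at most $K$ move them by at least $T/2$.
\item For an edge as above, $g_t(\nu(v))=\nu(v')+O(1/T)$.
\end{itemize}

Define $\hat f_t$ by linear interpolation between the following values.
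For every edge $(v,v')$ with the label $t$ and both ends in $V$, put $\hat f_t(\nu(v)\pm1)=\nu(v')\pm1$.
For every integer $u\in[-P,P]$ at a distance at least $2$ from all these $\nu(v)$, put $\hat f_t(u)=g_t(u)$.
Outside $[-P,P]$ use the slope $1$.
Consecutive interpolation points are between $1$ and $2$ apart. So $\hat f_t$ has slopes $1+O(1/T)$, and $\hat f_w=g_w+O(1/T)$ on $[-P/2,P/2]$ for words of length at most $K$.
For $w,w'$ as in (c), the map $\hat f_w^{-1}\hat f_{w'}$ belongs to a non-empty word of even length at most $K$. Therefore $|\hat f_w-\hat f_{w'}|\ge T/3$ on $[-P/2,P/2]$.

Finally, stretch every interval $[\nu(v)-1,\nu(v)+1]$ by the factor $\ell_v$ and keep all other lengths.
This gives the chambers. Let $f_t$ be the map $\hat f_t$ in the new coordinates. Let $\Omega$ consist of the two images of $[-P/2,P/2]$, and let $a_0,a_1$ be the images of the left points $-P/4,P/4$.
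Property (b) holds by construction.
On a chamber with $\ell_v>1$, and on the preimage of such a chamber, the slope of $f_t$ is a ratio of half-lengths of adjacent levels. Elsewhere it is $1+O(1/T)$. This proves (a).
Stretching does not decrease distances and $U=\tO(1)$, so (c)--(e) follow.

The set $V$ is found by breadth-first search from the core.
The maps have $O(\Delta P)$ breakpoints in total, and all numbers are rationals with $\tO(1)$ bits.
\end{proof}

\begin{lemma}\label{Drift}
Let $\varphi_1,\dots,\varphi_k$, $k\le H$, be increasing piecewise linear bijections with slopes as in Lemma \ref{Tracks}(a).
Let $u_i=\varphi_i(u_{i-1})+\sigma_i$ or $u_i=\varphi_i(u_{i-1}-\sigma_i)$, where $0\le\sigma_i\le U$. Then, with the corresponding signs,
\[
u_k-\varphi_k\circ\dots\circ\varphi_1(u_0)=\sum_i\pm\sigma_i+o(1).
\]
In particular, the left-hand side is at most $2HU$ in absolute value.
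\end{lemma}
\begin{proof}
By induction the left-hand side equals $\sum_i\pm\theta_i\sigma_i$, where $\theta_i$ is a product of at most $H$ mean slopes.
So $\theta_i=1+O(1/L)$, and $U/L=o(1)$.
\end{proof}

\section{Constructing the strings}\label{Constr}
\subsection{The general scheme}
The \emph{local coordinate} of a point in a chamber is its signed distance from the centre of the chamber.
Its \emph{margin} is its distance from the nearer end. Points outside the chambers have margin $0$.
A chamber is long if $\ell_v=W$, and short otherwise.
Divide $[-W,W]$ into $m$ segments of length $3L$, one for every instruction of the long program.
Let the function $r_i$ equal $0$ before the middle third of the $i$-th segment, equal $1$ after it, and be linear on it.

Top letters are placed at \emph{sites} of three kinds.
\begin{itemize}
\item The terminal sites are $a_0$ and $a_1$.
\item The outer sites are the multiples of $1/N$ in $\Omega$ with margin less than $11HU$.
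\item The inner sites are the points with margin at least $10HU$ whose local coordinate is a multiple of $1/N$.
\end{itemize}
A point of two kinds counts as two sites. Every open interval of length $3/N$ in $\Omega$ contains a site.
Each site receives a name, and each name receives an undirected rooted graph. We call its vertices \emph{states} and its edges \emph{moves}.

An outer or terminal site has a name of its own. The states are the points of both lines, and the root is the site.
For every label $t$, a move joins each left point $u$ to the right point $f_t(u)+\sigma$.
Here $\sigma$ takes both values $0$ and $1$ for an outer site, only the value $0$ for $a_0$, and only the value $1$ for $a_1$.

Inner sites share their names.
Let $a$ be an inner site in $I_v$ with the local coordinate $x_a$, and let $i$ be the number of the first segment that contains $x_aW/\ell_v$.
The \emph{class} of a vertex $v'\in V$ is the pair $[v']=(\lambda(v'),\psi_i(v'))$.
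The name of $a$ is $([v],x_a)$; note that it determines $i$.
The states are pairs of a class and a real number, and the root is $([v],x_a)$.
The state of a point of $I_{v'}$ with the local coordinate $x$ is $([v'],x)$.

Let $(v',v'')$ be an edge with both ends in $V$ and the left end $v'$.
Call a pair $\rho,\rho'\in\{0,1\}^R$ \emph{admissible} for this edge if the following holds:
\begin{itemize}
\item the $i$-th instruction, executed for this edge, transforms $\rho$ into $\rho'$; for a control instruction this includes legality of the tuple it reads;
\item $\rho_0'=\rho_0$ unless $v'$ is in the core.
\end{itemize}
For every such edge, every admissible pair and every real $x$, a move joins the states
\begin{equation}\label{Move}
([v'],x)\quad\text{and}\quad
\Big([v''],\ \frac{\ell_{v''}}{\ell_{v'}}\,x+\omega(\lambda(v'))\cdot\big(\rho+r_i(x)(\rho'-\rho)\big)\Big).
\end{equation}
The scalar product in (\ref{Move}) lies in $[0,U]$ and has slope at most $U/L$ in absolute value.
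So the second coordinate is an increasing bijective function of $x$, and Lemma \ref{Drift} applies to paths of moves.
A state $([v'],x)$ within $H$ moves of the root satisfies
\begin{equation}\label{Near}
|x-x_a\ell_{v'}/\ell_v|\le2HU,\qquad\text{and hence}\qquad |x|\le\ell_{v'}-7HU .
\end{equation}

The strings are now defined by one rule.
\emph{For every name, each point whose state is at a distance $k<H$ from the root carries a letter with this name and the height $H-k$.}
The letters of each line are sorted by position, and letters at the same position are sorted by a fixed order of names.
The top letters correspond exactly to the sites.
By (\ref{Near}), letters with inner names have margin at least $7HU$.

\begin{lemma}\label{Size}
The two strings have $\tO(2^N\Delta^{-1/2})$ letters and can be constructed in $\tO(2^N\Delta^{-1/2})$ time.
\end{lemma}
\begin{proof}
By Lemma \ref{Tracks}(e) there are $\tO(\Delta^{20K^5})$ outer and terminal sites.
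Each gives $O(\Delta^H)$ letters, so there are $\tO(\Theta)$ such letters. They are found by breadth-first search.

There are $\tO(\Delta^{1/2})$ classes and therefore $\tO(\Theta\Delta^{1/2})$ inner names.
By Lemma \ref{Views}(c), the moves (\ref{Move}) depend on the edge only through the classes of its ends.
For each of the constantly many homomorphisms we compute in advance the classes and one edge for every adjacent pair of classes. This takes $\tO(\Delta|V_0|)$ time.

For a fixed name, the effect of a move on the coordinate is determined by two levels and the pair $\rho,\rho'$.
So only $O((2\cdot4^R)^H)=\tO(1)$ coordinates occur within $H$ moves of the root.
Breadth-first search therefore takes $\tO(\Delta)$ time, and the name has $\tO(1)$ letters in every chamber.
Since $\Delta\le|V_0|$, the total is $\tO(\Theta\Delta^{1/2}|V_0|)$, which is $\tO(2^N\Delta^{-1/2})$ by (\ref{Count}).
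All positions are rationals with $\tO(1)$ bits, so sorting fits in the same bound.
\end{proof}

In the rest of this section $\Psi$ has at most one satisfying assignment.
Fix a label $t$, set all registers to zero, and pass the left chambers in their order.
In $I_v$ execute the long program for the edge $(v,g_t(v))$, and let $\rho^0,\dots,\rho^m$ be the successive contents of the registers.
By Lemmas \ref{Program} and \ref{Views}(b) all contents are in $\{0,1\}^R$, and between chambers only $\rho_0$ can be non-zero.
The register $\rho_0$ changes at most once, in a chamber of the core, when the edge and $z$ encode the satisfying assignment.

For a point $u\in I_v$ with the local coordinate $x$ define the \emph{offset}
\[
S_t(u)=\omega(\lambda(v))\cdot\Big(\rho^0+\sum_{i=1}^mr_i(x)(\rho^i-\rho^{i-1})\Big).
\]
Outside the chambers let $S_t(u)$ be the current value of $\rho_0$.
In a short chamber $S_t$ is constant.
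So $S_t$ is continuous, takes values in $[0,U]$, and has slopes at most $U/L$ in absolute value.
Thus
\[
F_t=f_t+S_t
\]
is an increasing bijection with slopes $1+o(1)$. These maps are used only in the analysis.

\begin{lemma}\label{Steps}
If one of the points $u$ and $F_t(u)$ carries a letter with an outer or inner name, then the states of these points are joined by a move of this name.
If the name is outer and $\Psi$ is unsatisfiable, then $S_t(u)=0$.
\end{lemma}
\begin{proof}
Let the name belong to an outer site $a$.
The point $u$ is connected to $a$ by at most $H$ steps of the kind considered in Lemma \ref{Drift}. So $|a-f_w(u)|\le2HU$ for a word $w$ of length at most $H$.
Suppose that $u$ has margin at least $L$ in a long chamber.
By Lemma \ref{Tracks}(b) the point $f_w(u)$ has margin at least $L/2$. Then $a$ has margin at least $L/2-2HU\ge11HU$, a contradiction.
Hence $S_t(u)$ is a value that $\rho_0$ has outside the chambers. It is $0$ or $1$, and it is $0$ if $\Psi$ is unsatisfiable.

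Let the name be $([v],x_a)$, with the instruction number $i$.
The point that carries the letter has margin at least $7HU$, and $0\le S_t(u)\le U$.
By Lemma \ref{Tracks}(b), the points $u$ and $F_t(u)$ lie in the chambers of the ends $v',v''$ of an edge with the label $t$.
Let $x$ be the local coordinate of $u$.
The pair $\rho^{i-1},\rho^i$ of the execution in $I_{v'}$ is admissible, and it remains to check that
\[
S_t(u)=\omega(\lambda(v'))\cdot\big(\rho^{i-1}+r_i(x)(\rho^i-\rho^{i-1})\big).
\]
If $I_{v'}$ is short, both sides equal $\rho_0$.
If it is long, Lemma \ref{Drift} gives $|x-x_aW/\ell_v|\le2HU<L$. Then $r_k(x)=1$ for $k<i$ and $r_k(x)=0$ for $k>i$, and the equality follows.
\end{proof}

\subsection{The satisfiable case}
\begin{lemma}\label{Yes}
If $\Psi$ has exactly one satisfying assignment, then the strings have a tight alignment.
\end{lemma}
\begin{proof}
Let $t$ be the label of the edge that encodes this assignment.
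Then $S_t=0$ before all chambers and $S_t=1$ after them.
By Lemmas \ref{Tracks}(d) and \ref{Drift}, for this $t$ the first statement of Lemma \ref{Steps} holds for the terminal names as well.

Pair a letter at a left point $u$ with the letter of the same name at $F_t(u)$ whenever both exist.
This preserves order because $F_t$ is increasing.
If at least one of the two letters exists, the two states are adjacent, and their distances from the root differ by at most $1$.
So paired heights differ by at most $1$, and an unpaired letter has height $1$.
\end{proof}

\subsection{The unsatisfiable case}
Let $\mu(\lambda)=\sum_j\omega_j(\lambda)$ and
\[
\Lambda(\lambda)=\{\,p+q\,\mu(\lambda)\ :\ p,q\in\mathbb Z,\ |q|\le K\,\}.
\]
This set is symmetric about $0$ and has at most $2K+1$ points in any interval of length less than $1$.
At each level at most one weight is not an integer. So $\omega(\lambda)\cdot\eta\in\Lambda(\lambda)$ for every integer vector $\eta$ with entries in $[-K,K]$.

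\begin{lemma}\label{Barrier}
Let $\Psi$ be unsatisfiable, let $a$ be an outer or inner site, and let $w$ be a word of odd length less than $H$ that starts on the side of $a$.
Let a point $y$ of the other line carry a letter with the name of $a$, and let $|y-F_w(a)|\le1$.
Then $y-F_w(a)$ is within $o(1)$ of an integer if $a$ is outer, and within $o(1)$ of $\Lambda(\lambda(v))$ if $a$ is an inner site in $I_v$.
\end{lemma}
\begin{proof}
By induction with Lemma \ref{Steps}, the successive images of $a$ under the factors of $F_w$ form a path of moves from the root, and each of them carries a letter.

If $a$ is outer, the same lemma gives $F_w(a)=f_w(a)$.
By Lemma \ref{Drift}, $y=f_{w'}(a)+p+o(1)$ for a word $w'$ of odd length less than $H$ and an integer $p$ with $|p|<H$.
Lemma \ref{Tracks}(c) forces $w'=w$, which proves the claim.

Let $a$ be inner, with the instruction number $i$.
The point $F_w(a)$ has margin at least $7HU$, so $y$ lies in the same chamber $I_{v'}$.
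We thus have two paths of fewer than $H$ moves from the root. They end at the states of $y$ and $F_w(a)$, which have the same class.
Put $\omega=\omega(\lambda(v))$ and $\theta=r_i(x_a)$. We claim that the final coordinate of either path is
\begin{equation}\label{End}
\frac{\ell_{v'}}{\ell_v}\,x_a+\sum\pm\,\omega\cdot\big(\rho+\theta(\rho'-\rho)\big)+o(1).
\end{equation}
The sum is over the moves of the path, with the sign $+$ for moves from left to right.

Indeed, Lemma \ref{Drift} gives (\ref{End}) with the actual scalar products from (\ref{Move}).
Such a product depends on $r_i(x)$ only if the left end of the move has level less than $D_0$.
Then all half-lengths along the path equal $W$, so $|x-x_a|\le2HU$ by (\ref{Near}).
Replacing $r_i(x)$ with $\theta$ changes the product by at most $2HU^2/L=o(1)$.
After that, replacing the weights with $\omega$ changes it by at most $H/N$.

Subtracting the two expressions (\ref{End}) we obtain
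\begin{equation}\label{Diff}
y-F_w(a)=\omega\cdot(\eta+\theta\eta')+o(1).
\end{equation}
Here $\eta$ and $\eta'$ are the signed sums of the vectors $\rho$ and $\rho'-\rho$ over the at most $K$ moves of both paths, with the signs of the second path reversed.
The entries of $\eta$ and of $\eta+\theta\eta'$ lie in $[-K,K]$.
Only the entry $\eta'_j$ of $\eta'$ can be non-zero, where $\rho_j$ is the target of the instruction.
It suffices to prove that $\omega_j\eta_j'=0$.

Suppose that the instruction is an input instruction.
The $\psi_i$-images of the edges of the first path and of the reversed second path form a closed walk of length at most $K$ in $G(\mathbb Q[\tau])$.
By Lemma \ref{Girth} the edges of this walk form a tree, so each is passed equally often in both directions.
By Lemma \ref{Views}(c) the difference $\rho_j'-\rho_j$ depends only on the image of the edge. Hence $\eta'_j=0$.

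Suppose that it is a control instruction and $\omega_j\ne0$.
If $j=0$ and $\lambda(v)>H$, the paths do not reach level $0$, and $\eta_0'=0$ by admissibility.
In all other cases the definition of the weights gives $\omega_k=B^k$ for all $k>j$.
Assume that $\eta_k\ne0$ for some $k>j$ and take the largest such $k$. Then
\[
|\omega\cdot(\eta+\theta\eta')|\ge B^k-K\,\frac{B^k-1}{B-1}>\frac{B^k}2>2,
\]
contrary to (\ref{Diff}). So $\eta_k=0$ for all $k>j$.
In particular, the signed sum of the legal tuples read by the instruction is zero.
Lemma \ref{Indep} gives $\eta'_j=0$.
\end{proof}

\begin{lemma}\label{No}
If $\Psi$ is unsatisfiable, then the strings have no covering alignment.
\end{lemma}
\begin{proof}
Suppose that a covering alignment exists.
List in order its pairs that contain a top letter, beginning with the top letter of $a_0$ and ending with that of $a_1$.
Let $(u,y)$ denote the left and right positions of a pair.
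The first pair has $y=f_w(a_0)$ for a word $w$ of odd length less than $H$.
Call $y-F_w(u)$ the deviation of a pair.

All offsets vanish outside the chambers, so $F_w=f_w$ at $a_0$ and $a_1$ by Lemma \ref{Tracks}(d).
Thus the first deviation is $0$.
By Lemma \ref{Drift} the last pair has $y=f_{w'}(a_1)+1+o(1)$ for a word $w'$ of odd length less than $H$.
Its deviation is $1+o(1)$ if $w'=w$. Otherwise it exceeds $1$ in absolute value by Lemma \ref{Tracks}(c).

All listed positions lie in $\Omega$ by Lemma \ref{Tracks}(d).
Since the alignment is covering, no site lies strictly between the positions of consecutive pairs on either line.
So these positions differ by at most $3/N$, and consecutive deviations differ by $o(1)$.
Therefore there is a run of consecutive pairs whose absolute deviations stay in $[1/4,1/2]$ and pass from $1/4+o(1)$ to $1/2-o(1)$.

Apply Lemma \ref{Barrier} to the site of a top letter in each pair of this run.
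If the site is on the right line, use the reversed word and the equality $u-F_w^{-1}(y)=-(1+o(1))(y-F_w(u))$.
The deviations in the run are far from integers, so all its names are inner.
Its left positions then have margin at least $7HU$. As they advance by steps $o(1)$, they all lie in one chamber $I_v$.
Each of the sites lies in a chamber whose level differs from $\lambda(v)$ by less than $H$, and $\mu$ changes by at most $1/N$ per level.
Hence all deviations in the run are within $o(1)$ of the single set $\Lambda(\lambda(v))$.
This set has a bounded number of points near $[1/4,1/2]$, so the absolute deviations cannot cross this interval by steps $o(1)$. This is a contradiction.
\end{proof}

\section{The result}\label{Result}
\begin{theorem}
Let $C\ge1$ and $\gamma=10^{-9}C^{-5}$.
Suppose that one of the following distances between curves with at most $n$ vertices can be approximated within the factor $C$ in $O(n^{1+\gamma})$ time:
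\begin{itemize}
\item the Fr\'echet distance between open curves on a line, continuous or discrete;
\item the Fr\'echet distance between closed curves on a line;
\item the Fr\'echet distance between simple closed polygons in the plane.
\end{itemize}
Then, for every $s(N)=o(N)$, satisfiability of circuits with $N$ inputs and depth $s(N)$ can be decided by a bounded-error randomized algorithm in $O(2^{(1-\gamma)N})$ time.

Consequently, under the Hypothesis none of these distances can be approximated within any constant factor in $n^{1+o(1)}$ time, and the factor of an $O(n^{1+\eps})$-time algorithm is $\Omega(\eps^{-1/5})$.
\end{theorem}
\begin{proof}
Add a constant number of unused inputs so that (\ref{Count}) can be satisfied.
By the theorem of Valiant and Vazirani \cite{VV}, one can sample in polynomial time $O(N)$ parity constraints that leave exactly one element of a given non-empty set of assignments with probability $\Omega(1/N)$.
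Let $\Psi$ be the conjunction of the circuit and these constraints. Its depth is $o(N)$.

Construct the strings for $\Psi$, write their names with $O(N)$ bits, and form the curves $X$ and $Y$ of Section \ref{Strings}.
By Lemmas \ref{Yes} and \ref{Curves}, both $\delta(X,Y)$ and $\delta_c(X,Y)$ are at most $4$ if $\Psi$ has exactly one satisfying assignment.
By Lemmas \ref{No} and \ref{Curves}, both are at least $H/2$ if $\Psi$ is unsatisfiable.

For the discrete distance, subdivide all edges into unit edges. This multiplies the size by a constant.
The distance $\delta_d$ is at least $\delta$ and exceeds it by at most the length of the longest edge \cite{EM}, that is, by at most $1$.

For simple polygons, give the vertices of each curve a second coordinate that strictly increases from $0$ to $1$, and close the curve with the segment $\{-H\}\times[0,1]$.
The polygons are simple. Their distance is at most $\delta(X,Y)+1$, and projection to the first coordinate shows that it is at least $\delta_c(X,Y)$.

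In every version the distance is at most $5$ in the first case and at least $H/2>5C$ in the second, so the approximation algorithm separates the two cases.
Reduce its error by $O(\log N)$ repetitions, repeat the whole procedure $O(N)$ times, and accept if the first case is ever reported.
This decides satisfiability with bounded error. The answers for circuits $\Psi$ with several satisfying assignments do no harm, since the original circuit is then satisfiable.

Finally, $K\le22C$ gives $1/(48K^5)\ge4\gamma$.
By Lemma \ref{Size} and (\ref{Count}), the construction time and the number of vertices are $\tO(2^{(1-4\gamma)N})$.
The total time is $\tO(2^{(1-4\gamma)(1+\gamma)N})=O(2^{(1-\gamma)N})$.
\end{proof}

\end{document}
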